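\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fT}{\mathfrak T}
\newcommand{\cG}{\mathcal G}
\newcommand{\ve}{\varepsilon}
\newcommand{\ri}{\mathrm{rad}_{\rm int}}
\newcommand{\re}{\mathrm{rad}_{\rm ext}}

\begin{document}
\title{Logarithmic corrections for spanning trees of critical transitive networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every transitive graph of four-dimensional volume growth, in particular on the Heisenberg group, the past of a vertex in the uniform spanning tree has volume, intrinsic radius and extrinsic radius at least $n$ with probabilities of orders $(\log n)^{1/6}n^{-1/2}$, $(\log n)^{1/3}n^{-1}$ and $(\log n)^{2/3}n^{-2}$, respectively. This universality was conjectured by Hutchcroft and Sousi, who treated $\mathbb Z^4$. For the volume we obtain exact asymptotics. The first two estimates use only that return probabilities are of order $n^{-2}$, and so they hold also for long range forests at their critical dimension. This is done by decoupling loop-erased walks over blocks of time scales and showing that the union of branches from a sparse random set is hit at an asymptotically exponential time.
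\end{abstract}
\maketitle

\section{Introduction}

Let $\fF$ be the wired uniform spanning forest of a transient transitive graph, oriented towards infinity. The past $\fP$ of a vertex $o$ consists of the vertices whose path to infinity goes through $o$. We denote by $|\fP|$ its cardinality, and by $\ri$ and $\re$ the largest distance from $o$ to a vertex of $\fP$ in the forest and in the graph, respectively. On transitive graphs of polynomial growth of degree at least five, Hutchcroft \cite{Hu} showed that these variables have tails of orders $n^{-1/2}$, $n^{-1}$ and $n^{-2}$. For $\mathbb Z^4$, where the dimension is critical, Hutchcroft and Sousi \cite{HS} proved that
\begin{equation}\label{1.1}
P(|\fP|\ge n)\asymp\frac{(\log n)^{1/6}}{n^{1/2}},\qquad
P(\ri\ge n)\asymp\frac{(\log n)^{1/3}}{n},
\end{equation}
\begin{equation}\label{1.2}
c\,\frac{(\log n)^{2/3}}{n^2}\le P(\re\ge n)\le\frac{(\log n)^{2/3+o(1)}}{n^2}.
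\end{equation}
In the remarks after their Theorem 1.2 they conjectured that the same corrections hold on all transitive graphs of four-dimensional growth, including those rough-isometric to the Heisenberg group. They also left open the removal of $o(1)$ from (\ref{1.2}).

In this paper we prove this conjecture for (\ref{1.1}) and (\ref{1.2}), remove the $o(1)$, and replace the first relation in (\ref{1.1}) by an asymptotic equivalence. We find also the exact volume tail in the $o$-wired forest, for which \cite{HS} gives an upper bound on $\mathbb Z^4$. Our proof of (\ref{1.1}) uses no geometry, and so it covers critical long range networks as well. For the latter, logarithmic corrections for the loop-erased walk were observed numerically in \cite{XPFD}. A local scaling limit of the tree of $\mathbb Z^4$ was studied recently in \cite{Li}.

The arguments of \cite{HS} rest on Lawler's estimates for the loop-erased walk on $\mathbb Z^4$ \cite{La1,La2}, later sharpened by Lawler, Sun and Wu \cite{LSW}. We first derive such estimates from return probabilities alone. The product formula over scales, the use of cut times and the path decomposition which produces the exponent $1/3$ follow the plan of these works. We separate scales into growing blocks and short gaps and replace each block by a variable depending only on its own window. This device is used for weakly dependent sums in \cite{BP} and \cite[Section 3]{Ki}, and here it is applied on the logarithmic time axis.

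For the tree itself we do not use the interlacement algorithm on which \cite{HS} relies. We mark vertices at a small rate, as with the ghost field of \cite{AB}, and study the time at which a random walk hits the branches of the marked vertices. A differential inequality bounds the mean of this time from above, the Cauchy--Schwarz inequality bounds it from below, and the two bounds turn out to match.

The paper is organized as follows. Section \ref{sec2} contains definitions and statements. Section \ref{sec3} is devoted to random walk estimates and Section \ref{sec4} to the loop-erased walk. In Section \ref{sec5} we study the marked forest, and in Section \ref{sec6} we complete the proofs.

\section{Preliminaries and main results}\label{sec2}

\subsection{Transitive networks}
Let $p(x,y)$ be a symmetric irreducible stochastic matrix on a countable set $V$ with $p(x,x)\ge1/2$. The last condition is harmless, since holding changes neither loop erasures nor the forest. We fix $o\in V$ and assume that a transitive group $\Gamma$ of permutations of $V$ preserves $p$ and satisfies the mass transport identity
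\begin{equation}\label{mtp}
\sum_xF(o,x)=\sum_xF(x,o)\quad\text{for all $\Gamma$-invariant }F:V^2\to[0,\infty].
\end{equation}
This is automatic for random walks on groups. Let $p_n(x,y)$ be the $n$-step probabilities and $p_n=p_n(o,o)$. Our main assumption is
\begin{equation}\label{crit}
c(n+1)^{-2}\le p_n\le C(n+1)^{-2},\qquad n\ge0.
\end{equation}
Set
\[
g_j=\sum_{i\ge0}p_{i+j}\asymp\frac1{j+1},\qquad B_t=\sum_{0\le j\le t}g_j\asymp\log(t+2).
\]

Let $\fF$ be the oriented wired uniform spanning forest with conductances $p(x,y)$. It is generated by Wilson's algorithm rooted at infinity, run in any order (see \cite[Theorem 5.1]{BLPS}). The oriented path from $x$ to infinity is called the future of $x$ and denoted by $\gamma_x$. Thus $\fP=\{x:o\in\gamma_x\}$.

\begin{theorem}\label{thm1}
Let (\ref{mtp}) and (\ref{crit}) hold true. Then, with the constant $\kappa\in(0,\infty)$ from Proposition \ref{lerw},
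\begin{equation}\label{vol}
P(|\fP|\ge n)\sim\kappa\sqrt{6/\pi}\;B_{\sqrt n}^{1/6}\,n^{-1/2}\quad\text{as }n\to\infty,
\end{equation}
\begin{equation}\label{int}
P(\ri\ge n)\asymp(\log n)^{1/3}n^{-1}.
\end{equation}
\end{theorem}

For instance, let $V=\mathbb Z^d$ with $d\le3$ and let $p(x,y)$ be proportional to $|x-y|^{-3d/2}$ for $x\ne y$. The local limit theorem for stable laws gives $n^2p_n\to A>0$. Hence the theorem applies, with $B_n\sim A\log n$.

\subsection{Graphs of four-dimensional growth}
Consider a connected locally finite transitive graph whose balls of radius $r$ have $\asymp r^4$ vertices, and let $p$ be its lazy simple random walk $S$. Such a graph is amenable, and so (\ref{mtp}) holds true (see \cite[Chapter 8]{LP}). The Gaussian estimates of \cite[Section 14]{Wo} give (\ref{crit}) and, with the strong Markov property,
\begin{equation}\label{gauss}
P\Big(\max_{t\le s}d(o,S_t)\ge r\Big)\le Ce^{-cr^2/s},
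\end{equation}
where $d$ is the graph distance. The $o$-wired forest is generated by Wilson's algorithm rooted at $o$ and at infinity. We denote by $\fT$ its tree containing $o$.

\begin{theorem}\label{thm2}
On every transitive graph of four-dimensional volume growth, (\ref{vol}) and (\ref{int}) hold true and
\begin{equation}\label{ext}
P(\re\ge n)\asymp(\log n)^{2/3}n^{-2},
\end{equation}
\begin{equation}\label{wired}
P(|\fT|\ge n)\sim g_0^{-1}\sqrt{6/\pi}\;B_{\sqrt n}^{1/2}\,n^{-1/2}.
\end{equation}
\end{theorem}

\begin{remark}
On Cayley graphs $n^2p_n$ has a positive limit \cite{Al}, and so the right hand side of (\ref{vol}) is asymptotic to a constant multiple of $(\log n)^{1/6}n^{-1/2}$. The radii are determined here only up to constants. We do not treat the radii of $\fT$, which are also estimated in \cite{HS}.
\end{remark}

\subsection{Walks and loop erasure}
Unless stated otherwise, $S,S',S^0,S^1,\dots$ are independent walks from $o$. We write $S[s,t]$ both for a path and for its set of vertices, and round noninteger times down. Invariant means $\Gamma$-invariant. The Markov property, transitivity and (\ref{mtp}) yield the following, for each fixed $s$.
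\begin{itemize}
\item[(I)] An invariant functional of $S[s,\infty)$ is independent of $S[0,s]$.
\item[(R)] An invariant functional of the paths $(S_{s-t})_{t\le s}$ and $(S_{s+t})_{t\ge0}$ has the same law as for two independent walks from $o$.
\end{itemize}
Both remain true if the functional involves also an independent random set with an invariant law.

The loop erasure $\LE$ of a finite or transient path lists its vertices at the \emph{surviving times}. The first surviving time is the last visit to the initial vertex. If $i$ survives, the next one is the last visit to the vertex occupied at time $i+1$. Equivalently, $i$ survives if and only if the path after $i$ avoids the loop erasure of the path up to $i$. We call $i$ a \emph{cut time} if the path after $i$ avoids the path up to $i$. The loop erasure is then the concatenation of the loop erasures of these two parts.

For $A\subset V$ and a self-avoiding path $w$ from $x$ to $y$ with reversal $w^*$,
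\begin{equation}\label{rev}
\begin{split}
&P_x\big(S[0,i]\cap A=\emptyset,\ \LE(S[0,i])=w\big)\\
&\qquad=P_y\big(S[0,i]\cap A=\emptyset,\ \LE(S[0,i])=w^*\big)
\end{split}
\end{equation}
(cf. \cite[Lemma 7.2.1]{La1}). Indeed, the generating function in $i$ of either side equals $\prod_kzp(w_k,w_{k+1})$ times the determinant of the restriction to $w$ of the Green function of $zp$ on $V\setminus A$.

\section{Auxiliary estimates}\label{sec3}

The matrix $p$ is a nonnegative self-adjoint contraction of $\ell^2(V)$. Hence $p_n(x,y)\le p_n$ and the sequence $p_n$ is nonincreasing and convex. By (\ref{crit}),
\begin{equation}\label{diff}
0\le p_n-p_{n+r}\le Cr(n+1)^{-3}.
\end{equation}
Summing $P(S_i=S'_j)=p_{i+j}$ and $P(S_i=S_j)=p_{|i-j|}$ we obtain for $1\le r\le N$,
\begin{equation}\label{far}
P\big(S[0,r]\text{ meets }S[N,\infty)\cup S'[N,\infty)\big)\le Cr/N.
\end{equation}

\begin{lemma}\label{mix}
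For $1\le r\le m$,
\[
E\|p_{m-r}(S_r,\cdot)-p_m(o,\cdot)\|_1\le C(r/m)^{1/4}.
\]
Hence, if two events depend on boundedly many independent walks, one through times at most $r$ and the other through times at least $m$, then their covariance is $O((r/m)^{1/4})$.
\end{lemma}
\begin{proof}
We can assume that $r\le m/2$. The expected squared $\ell^2$ norm of the difference is $p_{2m-2r}-p_{2m}\le Crm^{-3}$. The set $U=\{y:p_N(o,y)\ge p_N/2\}$ has at most $CN^2$ elements, and by Markov's inequality
\[
P(S_m\notin U)\le2(1-p_{N+m}/p_N)\le Cm/N.
\]
Applying the Cauchy--Schwarz inequality on $U$ we get the bound $CN(r/m^3)^{1/2}+Cm/N$. Now take $N=\lceil m(m/r)^{1/4}\rceil$. The second assertion follows by the Markov property.
\end{proof}

\begin{lemma}\label{green}
There is $c_0>0$ such that for all $A>0$ and $m\ge2$,
\[
P\Big(\sum_{i,j\le m}p_j(o,S_i)<c_0\log m\Big)\le C_A(\log m)^{-A}.
\]
\end{lemma}
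\begin{proof}
Let $\psi_k(x,y)=\sum_jp_j(x,y)/\sum_jp_j$, with both sums over $2^k\le j<2^{k+1}$. This kernel is positive semidefinite with unit diagonal, and so $d_k=(1-\psi_k)^{1/2}\le1$ is an invariant pseudometric. By (\ref{diff}), $Ed_k(o,S_t)^q\le Ct2^{-k}$ for $q\ge2$.

Fix an integer $b$, put $J=[\log_2m]$, and let $\mathrm{Av}_k$ denote the average over $0\le i<2^{k-b}$. Since $\psi_k\ge1-d_k$, the sum in question is at least
\[
c2^{-b}\sum_{b\le k<J}\big(1-\mathrm{Av}_k\,d_k(o,S_i)\big).
\]
With $t_l=2^l-1$ set
\[
Y_l=\sum_{k>l+b}\mathrm{Av}_k\,d_k(S_{i\wedge t_l},S_{i\wedge t_{l+1}}).
\]
By the triangle inequality our sum is at least $c2^{-b}(J-b-\sum_{l<J}Y_l)$. The $Y_l$ are independent by (I), and $\|Y_l\|_q\le C_q2^{-b/q}$. Choose $b$ so that $EY_l\le1/4$. Then Rosenthal's inequality gives $P(\sum_{l<J}Y_l>J/2)\le C_qJ^{-q/2}$ for every $q\ge2$.
\end{proof}

\begin{lemma}\label{hit}
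Let $2\le m\le n\le m^2$ and $H=P(S'(m,n]\text{ meets }S[0,\infty)\,|\,S)$. Then $\|H\|_2\le C\log(2n/m)/\log m$.
\end{lemma}
\begin{proof}
Call $i$ good if $\sum_{t,j\le m}p_j(S_i,S_{i+t})\ge c_0\log m$. Write $H\le H'+H''$, where $H'$ and $H''$ are the conditional probabilities to meet some $S_i$ with $i$ good and not good, respectively. By (I) and Lemma \ref{green},
\[
E(H'')^2\le EH''\le C(\log m)^{-3}\sum_{m<j\le n}g_j\le C(\log m)^{-2}.
\]
The strong Markov property of $S'$ yields
\[
c_0H'\log m\le Z=\sum_{i\ge0}\sum_{m<j\le2n}p_j(o,S_i).
\]
Here $Z$ is an additive functional of $S$ with $\sup_xE_xZ\le\sum_{m<j\le2n}g_j\le C\log(2n/m)$. It remains to use $EZ^2\le2(\sup_xE_xZ)^2$.
\end{proof}

\section{Estimates for loop-erased walks}\label{sec4}

For large $n$ we put
\[
u=\log n,\qquad K=K(n)=\exp((\log u)^2),\qquad\ve=(\log u)^2/u.
\]
A quantity is called \emph{negligible} if it is $O(u^{-A})$ for every $A$. All negative powers of $K$ are negligible.

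\subsection{Avoidance events}
For $N\le\infty$ let $w=\LE(S^0[0,N])$. We use the same symbol $F_n^N$ for three types of events:
\begin{itemize}
\item[(i)] $S^1[1,n]$ avoids $S^0[0,N]$;
\item[(ii)] $S^1[1,n]$ avoids $w$;
\item[(iii)] $S^1[1,n]$ and $S^2[1,n]$ avoid $w$, and $S^3[1,n]$ avoids $w\setminus\{o\}$.
\end{itemize}
Put $q=1$ in (i) and (ii), and $q=3$ in (iii). Let $F_n=F_n^\infty$ and $f(n)=P(F_n)$. For the three types we denote $f(n)$ also by $f_0(n)$, $a(n)$ and $\theta(n)$, respectively. Let $I(m,n)$ be the event that $S^b(m,n]$ meets $S^0[0,\infty)$ for some $1\le b\le q$. Then $F_m^N\setminus I(m,n)\subset F_n^N\subset F_m^N$ for $m\le n$.

Let $n\le N$ and $M=\lceil\sqrt{nN}\rceil$. If $S^0[0,M]$ avoids $S^0[N,\infty)$, then all paths $S^0[0,N']$, $N'\ge N$, have the same surviving times in $[0,M]$. If also all $S^b[0,n]$ avoid $S^0[M,\infty)$, then the events $F_n^{N'}$ coincide. Hence, by (\ref{far}),
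\begin{equation}\label{loc}
P(F_n^N\triangle F_n^{N'})\le C(n/N)^{1/2},\qquad n\le N\le N'\le\infty.
\end{equation}

Considering the last $j\le N$ with $S^1_j\in S^0[0,\infty)$ we obtain for $N>n$,
\[
1\le\sum_{j\le N}g_jf_0(N-j)\le B_Nf_0(n)+Cn/(N-n).
\]
Taking for $N$ a large multiple of $n$ gives $f_0(n)\ge c/u$. By Jensen's inequality, for all three types,
\begin{equation}\label{low}
f(n)\ge f_0(n)^q\ge cu^{-3}.
\end{equation}
Thus negligible errors are negligible also relative to $f(n)$.

\begin{lemma}\label{slow}
For each integer $A\ge1$,
\[
P\big(F_{n/K^A}\cap I(n/K^A,nK^A)\big)\le C_A\ve f(n).
\]
Moreover, $P(F_r^N\triangle F_n)\le C_A\ve f(n)$ if $n/K^A\le r\le nK^A$ and $N\ge n/K^A$.
\end{lemma}
\begin{proof}
Let $m_l=[nK^{A-l}]$ and $\phi_l=f(m_l)$ for $l\ge0$, with $f(0)=1$. For $l\le\sqrt u$ consider the event
\[
F_{m_{l+1}}\cap I(m_{l+1},m_l)\subset F_{m_{l+4}}\cap I(m_{l+1},m_l).
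\]
By (\ref{far}) and (\ref{loc}), with a negligible error we can replace $F_{m_{l+4}}$ by $F_{m_{l+4}}^{m_{l+3}}$, and $S^0[0,\infty)$ by $S^0[m_{l+2},\infty)$ in the definition of $I$. Lemmas \ref{mix} and \ref{hit} and (\ref{low}) now give
\begin{equation}\label{rec}
\phi_{l+1}-\phi_l\le P\big(F_{m_{l+1}}\cap I(m_{l+1},m_l)\big)\le C\ve\phi_{l+4}.
\end{equation}
Let $l_*$ maximize $2^{-l}\phi_l$. By (\ref{low}), $l_*=O(\log u)$. If $l_*\ge1$, then (\ref{rec}) yields
\[
\phi_{l_*}/2\le\phi_{l_*}-\phi_{l_*-1}\le C\ve\phi_{l_*+3}\le8C\ve\phi_{l_*},
\]
which is impossible for large $n$. Therefore $\phi_l\le2^l\phi_0\le2^lf(n)$.

Splitting according to the earliest interval $(m_{l+1},m_l]$, $l<2A$, in which an intersection occurs, we obtain the first assertion from (\ref{rec}). For the second one, let $r'=n/K^{A+1}$ and observe that $F_r^N\triangle F_n$ is contained in the union of $F_{r'}^N\triangle F_{r'}$ and $F_{r'}\cap I(r',nK^A)$.
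\end{proof}

\begin{lemma}\label{cut}
A given subinterval of $[0,n]$ of length at least $n/K^A$ contains a cut time of $S$ with probability at least $1-C_A\ve$.
\end{lemma}
\begin{proof}
Let $r=[n/K^{A+1}]$ and place in the subinterval $J=[K/3]$ disjoint windows $[t-r,t+r]$. Call a center $t$ a local cut time if $S[t-r,t]$ avoids $S(t,t+r]$. These events are independent. By (R) and Lemma \ref{slow} their probability is $\rho=(1+O(\ve))f_0(n)$. Hence there are at least $J\rho/2$ local cut times, except with a negligible probability.

A center is a true cut time with probability at least $f_0(nK)-C/K\ge(1-C\ve)\rho$. So the expected number of local cut times which are not cut times is at most $C\ve J\rho$. Markov's inequality completes the proof.
\end{proof}

\subsection{Sharp asymptotics}

\begin{proposition}\label{lerw}
As $n\to\infty$ we have $\theta(n)\sim1/(3B_n)$ and $a(n)\sim\kappa B_n^{-1/3}$ for some $\kappa\in(0,\infty)$.
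\end{proposition}
\begin{proof}
Let $n_k=[e^{k^2}]$ and $\eta=\LE(S^0[0,\infty))$. Set
\[
H_k=P\big(S^1(n_k,n_{k+1}]\text{ meets }\eta\,|\,S^0\big),\qquad\pi_k=EH_k,\qquad\Pi_k=\sum_{l<k}\pi_l.
\]
By Lemma \ref{hit}, $\|H_k\|_2=O(1/k)$. We write $m=n_k$ and $m'=n_{k+1}$.

\emph{Step 1. For types (ii) and (iii), $f(n_k)e^{q\Pi_k}$ has a finite positive limit.}
Here $K=K(m)$ and $\ve=O(k^{-2}\log^2k)$. Let $D$ be the event that $S^b(m,m']$ meets $\eta$ for some $b\le q$. Then
\[
P(D)=E\big(1-(1-H_k)^q\big)=q\pi_k+O(k^{-2}).
\]
The events $F_m\setminus F_{m'}$ and $F_m\cap D$ differ only if $S^3$ visits $o$ after time $m$, which has a negligible probability.

Define $D'$ as $D$, but with $\eta'=\LE(S^0[m/K^2,\infty))$ in place of $\eta$. Let $G$ be the event that the path $S^0[m/K^3,\infty)$ has no cut time in $[m/K^2,m/K]$. By Lemma \ref{cut}, $P(G)\le C\ve$. By (\ref{far}), outside of $G$ and of a negligible event the whole of $S^0$ has a cut time in this interval. Then $\eta$ and $\eta'$ have the same vertices outside of $S^0[0,m/K]$. Using (\ref{far}) again, we see that $D\triangle D'\subset G$ up to a negligible event.

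Let $F'=F_{m/K^5}^{m/K^4}$. By Lemma \ref{slow}, $P(F'\triangle F_m)\le C\ve f(m)$. By Lemma \ref{mix}, $F'$ has a negligible covariance with $D'$ and with $G$. Consequently, $P(F_m\cap D)=f(m)(P(D)+O(\ve))$, that is,
\begin{equation}\label{prod}
f(m')/f(m)=1-q\pi_k+O(k^{-2}\log^2k).
\end{equation}
The errors and $\pi_k^2$ are summable, which completes this step.

\emph{Step 2. We have $\pi_k\sim\theta(m)(B_{m'}-B_m)$.}
Suppose that $S'(m,m']$ meets $\LE(S[0,\infty))$. Let $x$ be the first vertex of this loop erasure which is met, $i$ its surviving time, and $j\le m'$ the last time with $S'_j=x$. With $w=\LE(S[0,i])$, the pair $(i,j)$ is characterized by the following conditions: $S_i=S'_j=x$, the paths $S(i,\infty)$ and $S'(j,m']$ avoid $w$, and $S'(m,j]$ avoids $w\setminus\{x\}$. Reverse $w$ by (\ref{rev}), reverse $S'[0,j]$, and move the root to $x$ by (\ref{mtp}). This gives
\begin{equation}\label{bridge}
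\pi_k=\sum_{m<j\le m'}\sum_{i\ge0}P(S^0_i=S^3_j,\ E_{ij}).
\end{equation}
Here, with $w=\LE(S^0[0,i])$, the event $E_{ij}$ says that $S^1[1,\infty)$ and $S^2[1,m'-j]$ avoid $w$ and that $S^3[0,j-m)$ avoids $w\setminus\{o\}$.

Now let $K=K(j)$. Call $(i,j)$ regular if $j-m\ge j/K$, $m'-j\ge j/K$ and $j/K\le i\le jK$. The sum of $p_{i+j}$ over all pairs in (\ref{bridge}) is $B_{m'}-B_m\asymp k$. Over irregular pairs it is $O(k/K(m))$, which is negligible.

For a regular pair put $r=j/K^8$, $R=j/K^2$ and $F=F_r^R$, of type (iii). By Lemma \ref{slow} and (\ref{prod}), $P(F)\sim\theta(m)$ uniformly. Clearly, $E_{ij}\subset F_r^i$. Given $S^0,S^1,S^2$ and $S^3[0,r]$, the probability of $S^3_j=S^0_i$ is at most $p_{j-r}\le CK^2p_{i+j}$. So, by (\ref{loc}),
\[
P(S^0_i=S^3_j,\ F_r^i\triangle F)\le Cp_{i+j}/K.
\]
The variable $Q=p_{i+j-2R}(S^0_R,S^3_R)$ has mean $p_{i+j}$ and does not exceed $p_{i+j-2R}$. Hence $E|Q-p_{i+j}|\le CK^{-2}p_{i+j}$ by (\ref{diff}), and
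\begin{equation}\label{main}
P(S^0_i=S^3_j,\ F)=E(Q1_F)=(1+o(1))\theta(m)p_{i+j}.
\end{equation}
This proves the upper bound for $\pi_k$.

For the lower bound fix $A$ and keep only regular pairs with $j/A\le i\le Aj$. This loses a fraction $O(1/A)$ of $B_{m'}-B_m$. On $F_r^i\setminus E_{ij}$ one of the following events occurs:
\begin{align*}
G_1&=\{S^1(r,\infty)\cup S^2(r,\infty)\cup S^3(r,j/2]\text{ meets }S^0[0,i]\},\\
G_2&=\{S^3(j/2,j-m)\text{ meets }S^0[0,i]\}.
\end{align*}
By Lemma \ref{slow}, (\ref{far}) and (\ref{loc}), $P(F\cap G_1)=o(\theta(m))$. Summing over the second half of $S^3[0,j]$ we obtain
\[
P(S^0_i=S^3_j,\ F\cap G_1)\le p_{[j/2]}P(F\cap G_1)=o(\theta(m))p_{i+j}.
\]
For $G_2$ run $S^3$ backwards from time $j$ and bound the contribution of the steps between $r$ and $j/2$ by $p_{[j/4]}$. This gives
\[
P(S^0_i=S^3_j,\ F\cap G_2)\le C_Ap_{i+j}E\big(1_F(W_1+W_2)\big),
\]
where $W_1$ and $W_2$ are the probabilities, given $S^0$, that a new walk from $S^0_i$ meets $S^0[0,R]$ and $S^0[R,i]$, respectively, at a time in $(m,m']$. We have $EW_1\le\sum_{t\le R}g_{i-t}\le CR/i$, which is negligible. By (I), $W_2$ is independent of $F$, and by (R) and Lemma \ref{hit}, $EW_2=O(1/k)$. Thus $G_2$ contributes $o(\theta(m))p_{i+j}$ as well. Together with (\ref{main}) this completes the step, on letting $A\to\infty$.

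\emph{Step 3.} By Step 1, $\theta(n_k)\sim c_3e^{-3\Pi_k}$ and $a(n_k)\sim c_1e^{-\Pi_k}$. By Step 2,
\[
e^{3\Pi_{k+1}}-e^{3\Pi_k}\sim3\pi_ke^{3\Pi_k}\sim3c_3(B_{n_{k+1}}-B_{n_k}).
\]
Hence $e^{3\Pi_k}\sim3c_3B_{n_k}$. This proves the proposition along $n_k$ with $\kappa=c_1(3c_3)^{-1/3}$. Monotonicity and $B_{n_{k+1}}\sim B_{n_k}$ extend it to all $n$.
\end{proof}

\subsection{Lengths of loop erasures}
For an interval of times $I$ let $\Lambda(I)$ be the maximum of $|\LE(S[J])|$ over intervals $J\subset I$, where $|\cdot|$ counts vertices.

\begin{lemma}\label{length}
As $n\to\infty$,
\begin{equation}\label{lln}
E\max_{J\subset[0,n]}\big||\LE(S[J])|-a(n)|J|\big|=o(na(n)).
\end{equation}
For all large $n$ and $s\ge n$ we have $P(\Lambda[0,s]\ge9a(n)s)\le e^{-s/n}$.
\end{lemma}
\begin{proof}
Let $r=[n/K]$. For $i\ge r$ let $\xi_i$ be the indicator of the event that $S(i,i+r]$ avoids $\LE(S[i-r,i])$. By (\ref{rev}), (\ref{mtp}) and Lemma \ref{slow}, $E\xi_i\sim a(n)$. The $\xi_i$ are $2r$-dependent, and so their partial sums up to $n$ have variances $O(n^2/K)$. Using monotonicity of these sums and a grid of $K^{1/4}$ points, we see that their maximal deviation from the mean has expectation $O(nK^{-1/4})$.

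Suppose that $[i-r,i+r]\subset J$ and that $S$ has cut times both in $[i-r,i)$ and in $[i,i+r]$. Then $i$ survives in $S[J]$ if and only if $\xi_i=1$. By Lemma \ref{cut}, the expected number of $i\in[r,n-r]$ without such cut times is $O(\ve n)$. This is $o(na(n))$ by Proposition \ref{lerw}, and (\ref{lln}) follows.

Next, $\Lambda(I\cup I')\le\Lambda(I)+\Lambda(I')$ if $I'$ immediately follows $I$. Indeed, consider the surviving times of $S[J]$. Those in $I$ survive also in $S[J\cap I]$. Those in $I'$ are the surviving times of the part of $S[J]$ which starts at the first of them.

Hence $\Lambda[0,s]$ is bounded by a sum over blocks of $r$ consecutive times. The terms are independent, lie in $[0,r]$, and by (\ref{lln}) their sum has mean at most $3a(n)s$. Chernoff's inequality gives the bound $\exp(-a(n)s/r)\le e^{-s/n}$.
\end{proof}

\section{The marked forest}\label{sec5}

\subsection{Marks and hitting rates}

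\begin{lemma}\label{finite}
Almost surely all pasts are finite.
\end{lemma}
\begin{proof}
Since $a(n)\to0$, a walk from any $y$ with $p(o,y)>0$ almost surely meets an independent loop-erased walk from $o$. By Wilson's algorithm, transitivity and irreducibility, any two futures merge.

Let $Z$ be the set of vertices with an infinite past. By (\ref{mtp}) the expected number of children of a vertex is one, and so each vertex of $Z$ has a child in $Z$. By (\ref{mtp}) again, it has exactly one. Since futures merge, $Z$ is empty or is a single two-sided infinite path.

In the latter case let $z(x)$ be the first vertex of $\gamma_x$ in $Z$. For an independent walk $S$, either $z(o)\in\gamma_{S_n}$ or $z(S_n)\in\gamma_o$. These two events have the same probability by (R). It tends to zero as $n\to\infty$, since $\gamma_{S_n}$ meets a fixed finite set with at most the probability that $S[n,\infty)$ does. Hence $Z=\emptyset$.
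\end{proof}

Give the vertices independent exponential clocks of rate one, independent of $\fF$. A vertex is \emph{$h$-marked} if its clock rings by time $h$. Let $\fF_h$ be the union of the futures of $h$-marked vertices, and let $\cG_h$ be the $\sigma$-algebra generated by these futures and clocks. Run Wilson's algorithm first from finitely many marked vertices and let them exhaust all marked vertices. This shows that, given $\cG_h$, the part of $\gamma_x$ outside of $\fF_h$ is the loop erasure of an independent walk from $x$ stopped just before it enters $\fF_h$.

For a fixed set $A\subset V$ denote by $\beta_x$ the loop erasure of a walk from $x$ stopped just before it enters $A$. Let $S$ be an independent walk from $y$, let $\tau_A\ge0$ be its entrance time to $A$, and put
\[
\Phi_s(A,y)=\sum_xP_y\big(\tau_A>s,\ \beta_x\text{ meets }S[0,s]\big).
\]
We write $\tau_h$ for $\tau_{\fF_h}$. By Lemma \ref{finite}, only finitely many vertices have futures meeting $S[0,s]$. Decomposing according to the first of their clocks to ring, we obtain for $0\le h_1<h_2$,
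\begin{equation}\label{russo}
P_y(\tau_{h_1}>s\ge\tau_{h_2}\,|\,\cG_{h_1})=\int_{h_1}^{h_2}E\big(\Phi_s(\fF_h,y)\,|\,\cG_{h_1}\big)\,dh.
\end{equation}

For $j\le s$ attach to $z=S_j$ two independent walks $X,X'$. Let $Y_{ij}$ be the event that $S[0,s]$ and $X[0,i]$ avoid $A$, and put $w=\LE(X[0,i])$. Let $\tilde E_{ij}$ be the intersection of $Y_{ij}$ with the following three events:
\begin{itemize}
\item $X'$ avoids $w$ from time $1$ until it enters $A$;
\item $S(j,s]$ avoids $w$;
\item $S[0,j]$ avoids $w\setminus\{z\}$.
\end{itemize}
Consider the first vertex $z$ of $\beta_x$ in $S[0,s]$, its surviving time $i$, and the last time $j\le s$ with $S_j=z$. Applying (\ref{rev}) and summing over $x$ we obtain, as in (\ref{bridge}),
\begin{equation}\label{tripod}
\Phi_s(A,y)=\sum_{i\ge0}\sum_{j\le s}P(\tilde E_{ij}).
\end{equation}

\begin{lemma}\label{factor}
As $n\to\infty$, uniformly in $A$, $y$ and $s,i\in[n/K,nK]$,
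\[
\theta(n)\Big(\sum_{j\le s}P(Y_{ij})-o(s)\Big)\le\sum_{j\le s}P(\tilde E_{ij})\le(1+o(1))\theta(n)\sum_{j\le s}P(Y_{ij})+O(sK^{-2}).
\]
\end{lemma}
\begin{proof}
Let $r=n/K^{30}$, $R=n/K^{20}$ and $L=n/K^{10}$. We can disregard $j\notin[L,s-L]$. Let $F$ be the event $F_r^R$ of type (iii) rooted at $z$, with $X$ as $S^0$, with $X'$ as $S^1$, and with the forward and backward parts of $S$ as $S^2$ and $S^3$. By (R) and Lemma \ref{slow}, $P(F)\sim\theta(n)$.

Let $Y'\supset Y_{ij}$ be the event that $S[0,j-L]$, $S[j+L,s]$ and $X[L,i]$ avoid $A$. Since $S[0,j]$ followed by $X$ is a walk from $y$,
\[
P(Y'\setminus Y_{ij})\le2P_y(j-L<\tau_A\le j+L).
\]
The sum of these bounds over $j$ is $O(L)$.

Condition on $S[0,j-r]$ and let $v=S_{j-r}$. This does not change the probability of $F$. Given also $S[j-r,j+r]$, $X[0,R]$ and $X'[0,r]$, which determine $F$, the points $S_{j+L}$ and $X_L$ are independent. By Lemma \ref{mix}, each of their conditional laws is within expected $\ell^1$ distance $O(K^{-2})$ of $p_{L+r}(v,\cdot)$. Hence $P(F\cap Y')=P(F)P(Y')+O(K^{-2})$, and so
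\begin{equation}\label{fy}
\sum_jP(F\cap Y_{ij})=P(F)\sum_jP(Y_{ij})+O(sK^{-2}).
\end{equation}

On $\tilde E_{ij}\setminus F$ either $F_r^i\triangle F_r^R$ occurs, or $X'$ enters $A$ by time $r$. The first event has probability $O(K^{-5})$ by (\ref{loc}). The second contributes at most $P_y(j<\tau_A\le j+r)$, whose sum over $j$ is $O(r)$. This gives the upper bound.

On $(F\cap Y_{ij})\setminus\tilde E_{ij}$ either $F_r^i\triangle F_r^R$ occurs, or $F$ occurs and one of the three avoiding walks meets $X[0,i]$ after its $r$-th step. By (R), (\ref{far}), (\ref{loc}) and Lemma \ref{slow}, this has probability $O(\ve\theta(n))$. The lower bound follows from (\ref{fy}).
\end{proof}

\subsection{The hitting time}
For $h>0$ set
\[
T_h=\Big(\frac{3B_{h^{-1/2}}}{2h}\Big)^{1/2},\qquad\ell_h=\kappa B_{h^{-1/2}}^{-1/3}\,T_h.
\]
Both functions are regularly varying at zero with index $-1/2$. For $h'\le h$,
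\begin{equation}\label{scale}
(h/h')^{1/2}\le\ell_{h'}/\ell_h\le T_{h'}/T_h\le C(h/h')^{2/3}.
\end{equation}
By Proposition \ref{lerw}, as $h\to0$,
\begin{equation}\label{half}
hT_h^2\,\theta(T_h)\to1/2,\qquad\ell_h\sim a(T_h)T_h.
\end{equation}

\begin{lemma}\label{tail}
For all $h>0$ and $x\ge1$ we have $P(\tau_h>xT_h)\le C\exp(-cx^{1/4})$.
\end{lemma}
\begin{proof}
We claim that for all small $\delta$, with $s=\lceil T_\delta\rceil$, and for all $h_1\ge0$ and $y\in V$,
\begin{equation}\label{step}
P_y(\tau_{h_1+\delta}>s\,|\,\cG_{h_1})\le1-c.
\end{equation}
Suppose that the left hand side is at least $3/4$. Then for $A=\fF_h$ with $h_1\le h\le h_1+\delta$ and for $i,j\le s/2$, the event $Y_{ij}$ has conditional probability at least $1/2$. Indeed, it requires only that two walks from $y$ of lengths at most $s$ avoid $A$. By (\ref{tripod}) and Lemma \ref{factor}, the integrand in (\ref{russo}) is at least $c\,\theta(s)s^2\ge c'/\delta$. This proves (\ref{step}).

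For $h$ below a small $h_0$ apply (\ref{step}) $N$ times, with $\delta=h/N$, to consecutive parts of the walk and consecutive intervals of marks. Since $s\le CNT_h$ by (\ref{scale}), we get
\[
P(\tau_h>CN^2T_h)\le(1-c)^N.
\]
This is stronger than required. Let now $h\ge h_0$. If $h\ge x$, use $P(\tau_h>0)\le e^{-h}$. If $h<x$, use $\tau_h\le\tau_{h_0}$ and $xT_h\ge c\sqrt x$.
\end{proof}

\begin{proposition}\label{expo}
As $h\to0$, the variable $\tau_h/T_h$ converges in distribution, and with all moments, to an exponential variable of mean one.
\end{proposition}
\begin{proof}
Let $U_h(s)=P(\tau_h>s\,|\,\cG_h)$ and $\phi_h(s)=EU_h(s)$. Re-rooting at $S_j$ by (R) gives
\begin{equation}\label{legs}
\phi_h(2j)=EU_h(j)^2\ge\phi_h(j)^2,
\end{equation}
and, when $A=\fF_h$ and $y=o$,
\begin{equation}\label{three}
EP(Y_{ij})=E\big(U_h(i)U_h(j)U_h(s-j)\big)\le\phi_h(i).
\end{equation}
We write $T=T_h$ and apply Lemma \ref{factor} with $n=[T]$.

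\emph{The mean from above.} Fix $x$ and put $\lambda=1-1/(xT)$. For $0<h'\le h$ set
\[
\mu(h')=T^{-1}\sum_s\lambda^s\phi_{h'}(s).
\]
In (\ref{tripod}) multiply the $i$-th term by $\lambda^i\le1$ and use the lower bound of Lemma \ref{factor}. The values of $s$ or $i$ outside of $[n/K,nK]$ contribute only $o(T^3)$ to the sum of $(s+1)\lambda^{s+i}$. By (\ref{russo}), (\ref{three}), Jensen's inequality and (\ref{half}), uniformly in $h'$,
\[
-\mu'(h')\ge\frac{\theta(T)}{T}\Big(E\Big(\sum_s\lambda^sU_{h'}(s)\Big)^3-o(T^3)\Big)\ge\frac{1-o(1)}{2h}\big(\mu(h')^3-o(1)\big).
\]
If $\mu(h)\ge1/2$, then $\mu\ge1/2$ on $(0,h]$, and so $(\mu^{-2})'\ge(1-o(1))/h$ there. Thus in any case $\mu(h)\le1+o(1)$. By Lemma \ref{tail}, $E\tau_h/T-\mu(h)\le C/x$. Letting $x\to\infty$ we obtain
\begin{equation}\label{mean}
E\tau_h\le(1+o(1))T_h.
\end{equation}

\emph{The tail from below.} Fix $x>0$ and put $s=\lceil xT\rceil$. By (\ref{russo}),
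\[
1-\phi_h(s)=\int_0^hE\Phi_s(\fF_{h'},o)\,dh'.
\]
By (\ref{tripod}) and (\ref{three}) the integrand is at most $(s+1)E\tau_{h'}$. By Lemma \ref{tail} and (\ref{scale}), the range $h'\le h/K$ therefore contributes $O(hT^2K^{-1/3})=o(1)$.

For $h'\ge h/K$ we have $T_{h'}\le CK^{2/3}T$. Hence, by Lemma \ref{tail}, the terms with $i\notin[n/K,nK]$ contribute $O(sT/K)$ to the integrand. The upper bound of Lemma \ref{factor} now yields
\[
E\Phi_s(\fF_{h'},o)\le(1+o(1))\theta(T)\,s\,E\tau_{h'}+O(sT/K).
\]
Since $\int_0^hT_{h'}\,dh'\sim2hT$, it follows from (\ref{mean}) and (\ref{half}) that $1-\phi_h(s)\le x+o(1)$.

Apply this with $x2^{-k}$ in place of $x$ and use (\ref{legs}) $k$ times. Letting $h\to0$ and then $k\to\infty$ we get
\[
\liminf_{h\to0}P(\tau_h>xT_h)\ge e^{-x},\qquad x>0.
\]
Together with (\ref{mean}) this forces convergence to the exponential law. The moments converge by Lemma \ref{tail}.
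\end{proof}

\section{Completing proofs of main results}\label{sec6}

\subsection{Volume}
Let $L_h$ be the number of vertices of $\gamma_o$ outside of $\fF_h$. We can realize it as $|\LE(S[0,\tau_h))|\le\min(\tau_h,\Lambda[0,\tau_h])$. By Lemmas \ref{length} and \ref{tail},
\begin{equation}\label{Ltail}
P(L_h>x\ell_h)\le C\exp(-cx^{1/4}),\qquad h>0,\ x\ge1.
\end{equation}
By (\ref{lln}), applied on $[0,xT_h]$ with arbitrary $x$, we have $L_h/\ell_h-\tau_h/T_h\to0$ in probability. Hence, by Proposition \ref{expo}, $L_h/\ell_h$ converges with all moments to an exponential variable of mean one.

Set $M(h)=P(o\in\fF_h)=1-Ee^{-h|\fP|}$. By Lemma \ref{finite}, $M(0+)=0$, and by (\ref{mtp}),
\[
M'(h)=\sum_xP(o\in\gamma_x\setminus\fF_h)=EL_h\sim\ell_h.
\]
Therefore
\begin{equation}\label{M}
M(h)\sim2h\ell_h=\kappa\sqrt6\,B_{h^{-1/2}}^{1/6}\,h^{1/2}.
\end{equation}
Karamata's Tauberian theorem \cite[Corollary 8.1.7]{BGT} gives $P(|\fP|\ge n)\sim M(1/n)/\sqrt\pi$, which is (\ref{vol}).

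\subsection{Radii}
We treat both radii together. The \emph{size} of a path in $\fF$ means its number of steps in the intrinsic case and its diameter in the graph in the extrinsic case. For a large $k$ choose $h$ so that $k\le\ell_h\le Ck$ in the intrinsic case, and $Ak^2\le T_h\le CAk^2$ in the extrinsic case. Here $A$ is a large constant. Then $h\ell_h$ has the order $(\log k)^{1/3}/k$ and $(\log k)^{2/3}/k^2$, respectively. So it suffices to show that $P(\mathrm{rad}\ge k)\asymp h\ell_h$.

\emph{Lower bound.} Let $\nu$ count the vertices of $\gamma_o\setminus\fF_h$ at distance at least $k$ from $o$. By (\ref{mtp}),
\[
E\nu\le E\big(|\fP|e^{-h|\fP|};\ \mathrm{rad}\ge k\big)\le h^{-1}P(\mathrm{rad}\ge k).
\]
In the intrinsic case $\nu=(L_h-k)_+$, and so $E\nu\ge c\ell_h$.

In the extrinsic case, a walk started in the ball of radius $k$ around $o$ spends an expected time at least $ck^2$ in the ball of radius $2k$, by (\ref{gauss}). The expected time spent by $S$ in the larger ball after time $s$ is at most $Ck^4/s$. Thus $S[T_h/2,\infty)$ meets the smaller ball with probability at most $C/A$. If it does not, then $\nu\ge L_h-\Lambda[0,T_h/2]$. Now $P(L_h\ge\ell_h)\to e^{-1}$, while $\Lambda[0,T_h/2]\le2\ell_h/3$ with probability tending to one by (\ref{lln}). For large $A$ we obtain again $E\nu\ge c\ell_h$.

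\emph{Upper bound.} In view of (\ref{M}) we can restrict ourselves to the event $o\notin\fF_h$. Put $h_j=2^jh$ and $k_j=k/(2(j+1)^2)$, so that $\sum_{j\ge0}k_j<k$. Let $\sigma_j(v)$ be the size of the part of $\gamma_v$ from $v$ to its first vertex in $\fF_{h_j}$. Let $W_j$ be the set of $h_{j+1}$-marked vertices $v$ with $\sigma_j(v)>k_j$.

Suppose that $x\in\fP$ is at distance at least $k$ from $o$. Cut the path from $x$ to $o$ at its entrance points to the sets $\fF_{h_j}$, which increase to $V$. For some $j\ge0$, the piece from the entrance to $\fF_{h_{j+1}}$ up to the entrance to $\fF_{h_j}$, or up to $o$ if that comes first, has size greater than $k_j$. Its initial vertex lies in the future of an $h_{j+1}$-marked vertex, and that vertex belongs to $W_j\cap\fP$. Hence, by (\ref{mtp}),
\[
P(\mathrm{rad}\ge k,\ o\notin\fF_h)\le\sum_{j\ge0}E(L_h;\ o\in W_j).
\]
If $o\in W_j$, then the clock of $o$ rings in $(h_j,h_{j+1}]$. By the lack of memory of the clock and the Cauchy--Schwarz inequality, the sum is at most
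\begin{equation}\label{chain}
\sum_{j\ge0}h_j\|L_h\|_2\,P(\sigma_j(o)>k_j)^{1/2}\le Ch\ell_h\sum_{j\ge0}2^jP(\sigma_j(o)>k_j)^{1/2}.
\end{equation}

In the intrinsic case $\sigma_j(o)=L_{h_j}$ and $\ell_{h_j}\le C2^{-j/2}k$ by (\ref{scale}). In the extrinsic case $T_{h_j}\le2^{-j/2}T_h$ and
\[
P(\sigma_j(o)>k_j)\le P(\tau_{h_j}>2^{-j/4}T_h)+P\Big(\max_{t\le2^{-j/4}T_h}d(o,S_t)>k_j/2\Big).
\]
By (\ref{Ltail}), Lemma \ref{tail} and (\ref{gauss}), in both cases $P(\sigma_j(o)>k_j)\le C\exp(-c2^{j/16})$. So (\ref{chain}) is $O(h\ell_h)$. This proves (\ref{int}) and (\ref{ext}).

\subsection{The $o$-wired forest}
Let $M_0(h)=1-Ee^{-h|\fT|}$. On a transient graph $\fT$ is almost surely finite whenever $\fP$ is (see \cite[Proposition 3.1]{LMS}), and so $M_0(0+)=0$.

For a fixed $h$ run both versions of Wilson's algorithm from the $h$-marked vertices, in the same order and with the same walks. Let $\Omega_h$ be the event that none of these walks visits $o$ before it meets the earlier branches. This is exactly the event that $\fT$ contains no marked vertex, and on it the two algorithms agree. Thus $P(\Omega_h^c)=M_0(h)$. Reversing a walk from $x$ which reaches $o$ before $\fF_h$, we get
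\[
M_0'(h)=\sum_xP(x\in\fT,\ \Omega_h)=\sum_{t\ge0}P\big(\Omega_h,\ S[1,t]\text{ avoids }\fF_h\cup\{o\}\big).
\]

Fix $j$ and let $\tau'$ be the entrance time to $\fF_h$ of the shifted walk $(S_{j+t})_{t\ge0}$. By (I) it is independent of $S[0,j]$, and it has the law of $\tau_h$. The number of $t$ counted in the last sum is at most $j+1+\tau'$. It differs by at most $j+1$ from $\tau'1_{\{o\notin S[1,j]\}}$, unless $\Omega_h$ fails, $\tau_h\le j$, or $S$ visits $o$ after time $j$. By the Cauchy--Schwarz inequality,
\begin{align*}
&\big|M_0'(h)-P(o\notin S[1,j])\,E\tau_h\big|\\
&\qquad\le j+1+CT_h\big(M_0(h)+P(\tau_h\le j)+P(o\in S(j,\infty))\big)^{1/2}.
\end{align*}
Let $h\to0$ and then $j\to\infty$. Since $P(o\notin S[1,\infty))=1/g_0$, we obtain $M_0'(h)\sim T_h/g_0$, and so
\[
M_0(h)\sim g_0^{-1}\big(6hB_{h^{-1/2}}\big)^{1/2}.
\]
The Tauberian theorem yields (\ref{wired}), completing the proofs of Theorems \ref{thm1} and \ref{thm2}. \qed

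\end{document}
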